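\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Coh}{\mathscr{C}oh}
\newcommand{\U}{\mathscr{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ST}{\overline{\mathrm{ST}}}
\newcommand{\pt}{\mathrm{pt}}

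\title{Compactness forces slope stability:\\ a converse to Langton's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study open conditions on sheaves of fixed rank $r$ and first Chern class on a smooth projective variety that satisfy the valuative criteria for a proper good moduli space. If $r\geq 3$ and the condition ignores codimension two, we show that it determines a movable curve class and lies between slope stability and slope semistability for this class. On surfaces in characteristic zero we prove the same for conditions that are compatible with twisting by ideals of points. When the N\'eron--Severi group is $\Z$, these results single out Mumford--Takemoto and Gieseker semistability. In rank two there are exotic conditions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$. Fix $r>0$ and $c\in\NS(X)$, and let $\Coh_r^c$ be the stack of coherent sheaves of rank $r$ and first Chern class $c$. Compact moduli spaces are usually extracted from this stack by choosing a polarization and discarding the unstable sheaves. Compactness then comes from Langton's theorem \cite{Lan75}. This paper is about the opposite implication: does compactness force the existence of a polarization?

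For curves of genus at least $2$, Fernandez Herrero, Wei{\ss}mann and Zhang \cite{FHWZ25} proved that semistability is the only open condition with a compact moduli space. Two new features appear in higher dimension. First, there are many polarizations, so the right one has to be constructed from the open substack. Second, the statement fails if all Chern classes are fixed. Dr\'ezet \cite[\S5.3.3]{Dre99} found a projective fine moduli space of torsion-free sheaves of rank $6$ on $\mathbb P^2$ that contains both stable and unstable sheaves. He asked how the moduli spaces of stable sheaves can be characterized \cite[\S1, Question 4]{Dre99}.

We therefore fix only $r$ and $c$, as on a curve, and require some compatibility between the different values of the higher Chern classes. Call a stack \emph{valuatively proper} if it is S-complete, $\Theta$-reductive, and satisfies the existence part of the valuative criterion for properness. In characteristic $0$, a quasi-compact open substack of $\Coh_r^c$ has a proper good moduli space exactly when it is valuatively proper \cite[Thm.~A]{AHLH23}.

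\begin{definition}
A \emph{Langton condition} is a nonempty valuatively proper open substack $\U\subset\Coh_r^c$ such that:
\begin{enumerate}
\item the sheaves in $\U$ are torsion-free in codimension one;
\item a torsion-free sheaf lies in $\U$ as soon as it agrees with a sheaf in $\U$ outside a closed subset of codimension two.
\end{enumerate}
\end{definition}

The basic example is slope semistability for an ample class, with torsion allowed in codimension two. Here limits exist by Langton's theorem \cite[Thm.~2.B.1]{HL10}, and the other two criteria hold because the filtrations they involve consist of subsheaves of equal slope. The definition also covers any nonempty open condition on torsion-free sheaves that depends only on the reflexive hull and has a proper good moduli space for each Hilbert polynomial. It mentions no polarization, no Harder--Narasimhan filtrations and no sheaves of other ranks.

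\begin{theorem}[Propositions \ref{prop:criterion} and \ref{prop:semistable}]\label{thm:A}
Let $\U\subset\Coh_r^c$ be a Langton condition with $r\geq3$. Then there is a nonzero movable curve class $\alpha$, unique up to scaling, such that for every torsion-free sheaf $E$ in $\Coh_r^c$ we have
\[
E\text{ is $\mu_\alpha$-stable}\ \Longrightarrow\ E\in\U\ \Longrightarrow\ E\text{ is $\mu_\alpha$-semistable}.
\]
\end{theorem}

This holds in every dimension and characteristic. If $\alpha$ is big, we can also say which strictly semistable sheaves belong to $\U$.

\begin{theorem}[Section \ref{sec:ties}]\label{thm:B}
In Theorem \ref{thm:A}, suppose that $\alpha$ is big and that $X$ is not a curve of genus at most $1$. Then there are real curve classes $\alpha_1,\dots,\alpha_s$ such that one of the following holds for the lexicographically ordered slope $\mu_\bullet=(\mu_\alpha,\mu_{\alpha_1},\dots,\mu_{\alpha_s})$.
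\begin{enumerate}
\item The torsion-free sheaves in $\U$ are exactly the $\mu_\bullet$-semistable ones.
\item The rank $r$ is even, $\U$ lies between $\mu_\bullet$-stability and $\mu_\bullet$-semistability, and a subsheaf of smaller rank can have the same slope $\mu_\bullet$ only if its rank is $r/2$.
\end{enumerate}
\end{theorem}

Gieseker semistability does see codimension two. On surfaces we can include it by asking for a weaker compatibility.

\begin{definition}
Let $X$ be a surface in characteristic $0$, and fix $\chi_0\in\Z$. A \emph{Gieseker condition} is a nonempty open substack $\U\subset\Coh_r^c$ of torsion-free sheaves with $\chi\equiv\chi_0\bmod r$ such that:
\begin{enumerate}
\item for each value of $\chi$, the corresponding part of $\U$ is empty or has a proper good moduli space;
\item if $E$ is torsion-free, then for all but finitely many points $x$ we have $E\in\U$ if and only if $E\otimes\m_x\in\U$.
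\end{enumerate}
\end{definition}

Gieseker semistability satisfies (2), because the torsion-free quotients of a slope semistable sheaf that have the same slope are all locally free outside one finite set.

\begin{theorem}[Section \ref{sec:surfaces}]\label{thm:C}
Theorems \ref{thm:A} and \ref{thm:B} hold for Gieseker conditions, with the functions $\mu_{\alpha_i}$ replaced by functions of the form $(\alpha_i\cdot c_1+a_i\chi)/\rk$, where $a_i\in\R$.
\end{theorem}

So in odd rank $r\geq3$, a Gieseker condition whose class $\alpha$ is ample is twisted Gieseker semistability for an infinitesimally perturbed polarization and twist. When there is no polarization to choose, we obtain uniqueness.

\begin{corollary}\label{cor:D}
Suppose that $\NS(X)\cong\Z$ and that $X$ is not a curve of genus at most $1$. If $r=2$, suppose also that $\NS(X)$ has an effective generator. Then the torsion-free sheaves in any Langton condition are exactly the slope semistable ones. If $X$ is a surface in characteristic $0$, then Gieseker semistability is the only Gieseker condition.
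\end{corollary}

\begin{remark}
For curves in characteristic $0$, the corollary is the theorem of \cite{FHWZ25} in the case of proper moduli spaces. That theorem also allows non-separated spaces. In higher Picard rank neither separatedness nor the hypothesis $r\geq3$ can be dropped, see Section \ref{sec:exotic}. We do not determine which classes on the boundary of the movable cone occur in Theorem \ref{thm:A}.
\end{remark}

Our method differs from the earlier ones. In \cite{WZ25} semistability is recovered from line bundles on a schematic moduli space. In \cite{FHWZ25} it is recovered from nonzero maps between bundles of increasing slope. Neither tool is available here. In other moduli problems compact open substacks need not come from a polarization at all, as the compactified Jacobians of \cite{Viv23,FPV24} show. For a general stack of finite type there are finitely many of them \cite{Zha26}.

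We degenerate a sheaf in $\U$ to direct sums and compare these with the limits that $\U$ provides. Sums of line bundles lead to an approximate Cauchy equation on $\NS(X)$, and Hyers' averaging argument \cite{Hye41} turns it into the class $\alpha$. This step needs three summands, much as Gleason's theorem \cite{Gle57} needs three dimensions. A descent on the rank then removes the error term. The use of opposite filtrations to exploit S-completeness comes from \cite{AHLH23,WZ25}. The generic modifications of Section \ref{sec:surfaces} are a standard tool in proofs of irreducibility, cf.~\cite[Ch.~9]{HL10}.

\section*{Notation and conventions}

Sheaves live on $X_K$, where $K$ is an algebraically closed extension of $k$ that we enlarge without comment. This changes neither $\NS(X)$, nor its effective classes, nor the numerical invariants of the subsheaves of a given sheaf. \emph{Generic} choices are made over such an extension, independently of all earlier choices. The letter $R$ denotes a discrete valuation ring with uniformizer $\pi$. After an extension we may assume that $R=\kappa[[\pi]]$ with $\kappa\supset K$ algebraically closed.

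A \emph{movable class} is a homomorphism $\alpha:\NS(X)\to\R$ that is nonnegative on effective divisors; over $\mathbb C$ this is the usual notion by \cite{BDPP13}. It is \emph{big} if it is positive on all nonzero pseudo-effective classes. On a surface these words mean nef and ample. We put $\mu_\alpha=\alpha(c_1)/\rk$, cf.~\cite{GKP16}. Stability and semistability are tested on nonzero subsheaves of smaller rank.

S-completeness of $\U$ says that every morphism $\ST_R\setminus0\to\U$ extends to $\ST_R=[\Spec(R[s,t]/(st-\pi))/\mathbb G_m]$. We use $\Theta$-reductivity in the following form. Consider a family in $\U$ over $R$ and a subsheaf of its generic fiber whose associated graded sheaf is in $\U$. Then the associated graded sheaf of the flat limit of this subsheaf is also in $\U$.

\section{Langton conditions are numerical}\label{sec:numerical}

Fix a Langton condition $\U$ of any rank. Until Section \ref{sec:surfaces} we work in the abelian category of coherent sheaves modulo those supported in codimension at least two. Its torsion-free objects will be called \emph{bundles}. A \emph{member} is an object isomorphic to a sheaf in $\U$. The \emph{class} of $E$ is $[E]=(\rk E,c_1(E))\in\Lambda:=\Z\oplus\NS(X)$, and we put $v=(r,c)$.

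\subsection{Families of bundles}

A bundle $E$ is described by its generic stalk $E_\eta$ and the lattices $E_D\subset E_\eta$ at the prime divisors $D$. An extension of $G$ by $F$ is given by finitely many \emph{principal parts} $p_D\in\Hom(G_\eta,F_\eta)$. Its lattices are $(1+p_D)(F_D\oplus G_D)$.

A \emph{family} over $T$ is a vector bundle on an open subset of $X\times T$ whose complement has codimension at least two in each fiber. Over $R$, the reflexive extension of a family is flat with torsion-free fibers. Hence a generization of a member is a member.

Families can be reglued along finitely many divisors $D$. Suppose that $V_D\subset X\times T$ is open and meets every $D\times\{t\}$, and that $g_D$ is an automorphism of the family on $V_D\setminus(D\times T)$. Using the $g_D$ as transition functions gives a family with lattices $g_D(t)E_{t,D}$.

\begin{lemma}\label{lem:deform}
\begin{enumerate}
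\item Two bundles of the same class are fibers of a family over a smooth connected curve.
\item Given two families over a smooth curve, every extension between their fibers at a point $t$ extends to a neighborhood of $t$.
\item Every inclusion of bundles $F\subset E$ with $\rk F<\rk E$ generizes to a saturated inclusion.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $\Pic^0(X)$ is divisible, a twist makes the two determinants isomorphic. Identify the generic stalks compatibly with this isomorphism. The lattices then differ at finitely many $D$, by elements $g_D\in\mathrm{SL}(E_\eta)$. Write each $g_D$ as a product of elementary matrices and multiply their off-diagonal entries by a parameter. Regluing and twisting give a family over $\mathbb A^1\times\Pic^0(X)$ that contains both bundles. Restrict it to the normalization of an irreducible curve through the two points.

(2) Lift the principal parts and reglue the direct sum.

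(3) Let $D$ be a divisor along which $F$ is not saturated, with local equation $z$. Choose a basis $(e_i)$ of $E_D$ such that the $z^{a_i}e_i$ with $i\leq j=\rk F$ form a basis of $F_D$. Define a nilpotent endomorphism $\nu$ of $E_\eta$ by $\nu(z^{a_i}e_i)=e_{i+1}$ for $i\leq j$ and $\nu(e_i)=0$ for $i>j$. Reglue $E$ by $(1+t\nu)^{-1}$ along each such $D$. In the new frame, $F_D$ is spanned by the vectors $z^{a_i}e_i+te_{i+1}$. These are independent modulo $z$ when $t\neq0$.
\end{proof}

\subsection{Subclasses and quotient classes}

A \emph{subclass} is the class of a subobject $F$ of a member with $0<\rk F<r$. We call $w$ a \emph{quotient class} if $v-w$ is a subclass.

\begin{proposition}\label{prop:three}
\begin{enumerate}[\upshape(I)]
\item Every subclass $w$ is the class of a saturated subobject of a member. If $\tau$ is the class of a nonzero torsion object, then $w-\tau$ is a subclass and is not a quotient class.
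\item If $E$ is a member, $F\subset E$, and $[F]$ is a quotient class, then $F\oplus E/F$ is a member.
\item Let $Y$ be torsion-free of class $v-u$.
\begin{enumerate}[\upshape(a)]
\item If $u$ is zero or a subclass, then there are a member $E$, a subobject $M\subset E$ of class $u$, and a nonzero map $E/M\to Y$. If $M_0$ has class $u$ and is a direct summand of a member, we can arrange that $M=M_0$ is a direct summand of $E$.
\item If $u$ is zero or a quotient class, then there are a member $E$, a subobject $M\subset E$ of class $v-u$, and a nonzero map $Y\to M$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
We first record two consequences of the valuative criteria.

(S) \emph{Let $F,G$ be bundles. If an extension of $G$ by $F$ and an extension of $F$ by $G$ are members, then so is $F\oplus G$.} Let $p_D$ and $q_D$ be the principal parts of the two extensions. Reglue $F\oplus G$ by $(1+sp_D)(1+tq_D)$. The resulting family over $\Spec K[s,t]$ has the two extensions as fibers at $(1,0)$ and $(0,1)$, and $F\oplus G$ at the origin. It is equivariant for the action of $\mathbb G_m$ that scales $F$, so it gives a family over $\ST_R$ for $R=K[[\pi]]$. The reflexive extensions over the two copies of $\Spec R$ define a morphism $\ST_R\setminus0\to\U$, which extends to $\ST_R$. The central fiber of this extension is torsion-free in codimension one, so the extension is a family in our sense. It agrees with the reglued family away from the central fiber, which has codimension two in a regular scheme. By Hartogs' lemma the central fibers agree too.

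($\Theta$) \emph{Let $\cF\to\cE$ be a fiberwise injective map of families over $R$, with special fiber $F\subset E$. If $E$ and the generic fiber of $\cF\oplus\cE/\cF$ are members, then so is $F\oplus E/F$.} This is $\Theta$-reductivity, applied to the reflexive extension of $\cE$ and the saturated subsheaf of its generic fiber defined by $\cF$.

We now prove (II). By Lemma \ref{lem:deform}(3) and ($\Theta$), we may assume that $G=E/F$ is a bundle. By the same lemma there is a member $E'$ with a saturated subobject $G'$ of class $[G]$. Lemma \ref{lem:deform}(1) connects $(F,G)$ to $(E'/G',G')$ over a curve. Let $(\tilde F,\tilde G)$ be the generic fiber. By Lemma \ref{lem:deform}(2), the members $E$ and $E'$ generize to extensions between $\tilde F$ and $\tilde G$ in the two directions. So $\tilde F\oplus\tilde G$ is a member by (S), and $F\oplus G$ is a member by ($\Theta$).

The first claim in (I) is Lemma \ref{lem:deform}(3). If $F\subset E$ has class $w$, elementary modifications give $F'\subset F$ of class $w-\tau$. Since $E/F'$ has torsion, (II) shows that $[F']$ is not a quotient class.

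For (III)(a), choose a member $E_0$ with a saturated subobject $M_0$ of class $u$. Choose a family $\cG$ over a curve that contains $E_0/M_0$ and $Y$. Its generic fiber $\tilde G$ is a quotient, with kernel $M_0$, of a generization $\tilde E$ of $E_0$. Let $R$ be the local ring of the curve at $Y$. After extending $R$, the member $\tilde E$ extends to a family $\cE$ whose special fiber $E$ is a member. Multiply $\tilde E\to\tilde G$ by a power of $\pi$ so that it extends to a map $\cE\to\cG$ that is nonzero on the special fiber. This map kills the flat limit $M\subset E$ of $M_0$, which proves the first claim. If $M_0$ is a summand of $E_0$, then $u$ is zero or a quotient class. By (II) the object $M\oplus E/M$ is a member, and so is its generization $M_0\oplus E/M$.

For (III)(b), deform the subobject instead of the quotient and rescale its inclusion in the same way.
\end{proof}

\subsection{A numerical criterion}\label{sec:criterion}

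The next two proofs use only Proposition \ref{prop:three} and the fact that members are torsion-free and stable under generization. We will reuse them in Section \ref{sec:surfaces}.

\begin{lemma}\label{lem:hom}
Let $Y\neq0$ be torsion-free and let $v=w_1+\dots+w_l+[Y]$ with $l\geq0$. If all $w_i$ are subclasses, then some member has a nonzero map to $Y$. If all $w_i$ are quotient classes, then $Y$ has a nonzero map to some member.
\end{lemma}

\begin{proof}
For $l\leq1$ this is (III). Otherwise we use descending induction on $\rk w_1$. Suppose that the $w_i$ are subclasses, realized by subobjects $F_i$ of members $E_i$. By (III) there are a member $E$, a subobject $M$ of class $w_1$, and a nonzero map
\[
E/M\to F_2\oplus\dots\oplus F_l\oplus Y.
\]
If its last component is nonzero, we are done. If not, some component has a nonzero image $I\subset F_i$. Then $[I]$ is both a subclass and a quotient class. By (II), the objects $\ker(E\to I)\oplus I$ and $I\oplus E_i/I$ are members. They contain $M\oplus I$ and $F_i/I$ respectively. Hence $w_1+[I]$ is a subclass, and $w_i-[I]$ is zero or a subclass. We conclude by induction.

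The second claim follows by reversing all arrows, starting from torsion-free quotients of members with classes $w_i$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $E$ be torsion-free of class $v$. Suppose that whenever the class of a subobject of $E$ is a quotient class, it is also a subclass. Then $E$ is a member. In particular, the members are determined by the set of subclasses.
\end{proposition}

\begin{proof}
Let $M\subsetneq E$ be a saturated subobject that is a direct summand of some member and has maximal rank. We allow $M=0$. By (III) there are a member $M\oplus G$ and a nonzero map $G\to E/M$. Let $I$ be its image and $M'\subset E$ the preimage of $I$.

Suppose that $\rk M'<r$. Then $[M']=[M\oplus I]$ is a quotient class. By (I) so is the class of the saturation of $M'$, which is therefore a subclass. Using (I) again, we see that $M'$ is saturated. By (II), the object $M\oplus I\oplus\ker(G\to I)$ is a member, and so is its generization $M'\oplus\ker(G\to I)$. This contradicts the choice of $M$.

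So $G\to E/M$ is injective. It is an isomorphism because both sides have the same class. Thus $M\oplus E/M$ is a member, and so is its generization $E$.
\end{proof}

\section{Recovering the polarization}\label{sec:polarization}

The goal of this section is the following statement.

\begin{proposition}\label{prop:semistable}
If $r\geq3$, then there is a nonzero movable class $\alpha$, unique up to scaling, for which every member is $\mu_\alpha$-semistable.
\end{proposition}

This implies Theorem \ref{thm:A}. Indeed, quotient classes then have slope at least $\mu_\alpha(v)$, so Proposition \ref{prop:criterion} applies to every $\mu_\alpha$-stable bundle of class $v$. The proof has three steps.
\begin{itemize}
\item In \S\ref{sec:alpha} we construct $\alpha$ and show that members are semistable up to a bounded error.
\item In \S\ref{sec:test} we construct bundles $Y$ to insert into Lemma \ref{lem:hom}. This needs care, because $\alpha$ may lie on the boundary of the movable cone.
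\item In \S\ref{sec:descent} we show that the error is zero.
\end{itemize}
The only properties of members that we use are (I) and Lemma \ref{lem:hom}. Their numerical content is preserved when all members are replaced by their duals, which exchanges subclasses and quotient classes. So every statement below has a dual version.

\subsection{The curve class}\label{sec:alpha}

Let $S$ (resp.\ $Q$) be the set of $x\in\NS(X)$ such that $(1,x)$ is a subclass (resp.\ a quotient class). Applying Lemma \ref{lem:hom} to a sum of line bundles gives:
\begin{equation}\label{eq:lines}
\text{if }x_1+\dots+x_r=c,\text{ then some }x_i\in S\text{ and some }x_j\in Q.
\end{equation}
Fix a very ample class $H$. Since $\U$ is nonempty, we have $x-mH\in S$ and $x+mH\in Q$ for $m\gg0$. By (I), the integer
\[
\varphi(x)=\max\{m: x+mH\in S\}
\]
is therefore well defined. We have $\varphi\geq0$ on $S$ and $\varphi\leq0$ on $Q$. Moreover $\varphi(x+H)=\varphi(x)-1$, and $\varphi(x+D)\leq\varphi(x)$ for effective $D$.

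We claim that $|\sum\varphi(x_i)|<r$ whenever $x_1+\dots+x_r=c$. Otherwise we could add multiples of $H$ to the $x_i$, without changing their sum, so that the $\varphi(x_i)$ become all positive or all negative. This contradicts \eqref{eq:lines}.

As $r\geq3$, we can compare the tuples $(x,y,c-x-y,0,\dots,0)$ and $(x+y,0,c-x-y,0,\dots,0)$. We obtain
\[
|\varphi(x+y)+\varphi(0)-\varphi(x)-\varphi(y)|<2r.
\]
Hence $\alpha(x)=-\lim_j2^{-j}\varphi(2^jx)$ exists and is additive, and $\alpha+\varphi$ is bounded. The class $\alpha$ is movable and $\alpha(H)=1$. It is bounded above on $S$ and below on $Q$. From now on slopes are taken with respect to $\alpha$, and we write
\[
\theta(j,x)=\alpha(x)-j\mu(v).
\]

The function $\theta$ is bounded above on subclasses. Indeed, let $w=(j,x)$ be a subclass. Choose a sum $Y$ of $j$ line bundles of slope at least $\mu(w)-1$ with $[Y]=w$; we can take $j-1$ of them of class $\lfloor\mu(w)\rfloor H$. Since $v-w$ is a quotient class, Lemma \ref{lem:hom} shows that one of the summands has its class in $S$.

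\subsection{Test bundles}\label{sec:test}

Call an effective divisor $D$ \emph{null} if $\alpha(D)=0$. We take $K$ uncountable.

\begin{lemma}\label{lem:curve}
Let $A,B$ be nonzero bundles. Suppose that every extension of $A$ by $B$ has a rational splitting with only null poles. Then for every bundle $E$ with $\mu(E)>\mu(B)$ there are a null divisor $Z$ and a nonzero map $A(-Z)\to E$.
\end{lemma}

\begin{proof}
Let $K'\subset K(X)$ be the ring of functions with only null poles. Their zeros are null as well, so $K'$ is a field. We will show that $\alpha$ is the degree on a curve over $K'$.

Put $W=A^\vee\otimes B$ and fix a prime divisor $D$ that is not null. Let $V$ be the union of the spaces $H^0(W(D+Z))$ over all null $Z$. It is a $K'$-vector space. By hypothesis it surjects onto the fiber of $W(D)$ at the generic point of $D$.

We claim that $V$ has countable dimension. The null divisors are parametrized by countably many irreducible projective varieties $T$. Fix $Z_0\in T$. For large $m$, the classes $\sum_{i=1}^m(Z_i-Z_0)$ with $Z_i\in T$ form an abelian subvariety of $\Pic^0(X)$. So for each $Z\in T$ there are $Z_i\in T$ and $f\in K(X)$ with
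\[
\operatorname{div}f=Z+Z_1+\dots+Z_m-(m+1)Z_0.
\]
Then $f\in K'$, and multiplication by $f$ sends $H^0(W(D+Z))$ into $H^0(W(D+(m+1)Z_0))$. This proves the claim.

It follows that $K(D)$ has countable dimension over $K'$. If $h\in K(D)$ were transcendental over $K'$, the uncountably many elements $1/(h-t)$ with $t\in K$ would be independent. So $K(D)$ is algebraic over $K'$, and $K(X)$ is the function field of a regular projective curve $C$ over $K'$.

The prime divisors that are not null define distinct closed points of $C$. Give such a point the weight $\alpha(D)$, and give all other points the weight $0$. The resulting function on divisors of $C$ vanishes on principal divisors and is nonnegative on effective ones. By Riemann--Roch it is nonnegative on all divisors of positive degree. Hence it is a positive multiple of the degree (cf.~\cite{AW45}). In particular every closed point of $C$ comes from a prime divisor that is not null.

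Bundles on $X$ thus restrict to vector bundles on $C$, with proportional slopes. The hypothesis says that $H^1(C,W)=0$, so $\chi(C,W)\geq0$. By Riemann--Roch we get $\chi(C,A^\vee\otimes E)>0$, and a nonzero section gives the required map.
\end{proof}

Let $k_+$ be the least rank of a subclass with $\theta\geq0$. Let $k_-$ be the least rank of a quotient class with $\theta\leq0$. We use these numbers only when such classes exist.

\begin{lemma}\label{lem:test}
Let $y$ be a class with $0<\rk y\leq k_+$.
\begin{enumerate}
\item If $\alpha(\NS(X))$ is dense in $\R$ and $\theta(y)<0$, then $y$ is the class of a sum of line bundles with $\theta<0$.
\item If $\alpha(\NS(X))$ is discrete and $\theta(y)\leq0$, then there is a bundle of class $y$ that is semistable or has $\theta<0$ on all nonzero subobjects.
\end{enumerate}
In particular, if $\theta(y)<0$, then some bundle of class $y$ has $\theta<0$ on all nonzero subobjects.
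\end{lemma}

\begin{proof}
(1) Choose all but one of the summands with $\theta(y)/\rk y<\theta<0$.

(2) For a bundle $Y$ of class $y$, let $A$ be its maximal destabilizing subobject and $B=Y/A$. By discreteness we can choose $Y$ so that $(\mu(A),\rk A)$ is lexicographically minimal. Suppose that $Y$ does not have the required property. Then $B\neq0$ and $\mu(A)\geq\mu(v)>\mu(B)$.

Consider any extension $0\to B\to Y'\to A\to0$, and let $A'\subset Y'$ be the maximal destabilizing subobject. We have $\mu(A')\geq\mu(A)$. Subobjects of $B$ have slope less than $\mu(A)$, and subobjects of $A$ have slope at most $\mu(A)$. So $A'$ injects into $A$ and has the same slope. By minimality it has the same rank. Thus $A/A'$ is supported on null divisors, and the extension splits away from them.

Lemma \ref{lem:curve} now gives a nonzero map from $A(-Z)$ to a member, with $Z$ null. Its image has $\theta\geq0$ and rank at most $\rk A<k_+$, a contradiction.
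\end{proof}

\subsection{Removing the error}\label{sec:descent}

\begin{proof}[Proof of Proposition \ref{prop:semistable}]
Let $\delta<\infty$ be the supremum of $\theta$ on subclasses, and suppose that $\delta>0$. Let $w$ be a subclass with $\theta(w)>0$. Subtract from $v-w$ subclasses of rank $k_+$ with $\theta\geq0$ until the remainder $y$ satisfies $0<\rk y\leq k_+$. Then $\theta(y)\leq-\theta(w)$. Choose $Y$ of class $y$ as in Lemma \ref{lem:test}. By Lemma \ref{lem:hom}, some member has a nonzero map to $Y$. The class of its image is a quotient class with $\theta<0$, so $k_-\leq\rk y\leq k_+$.

The dual argument gives $k_+\leq k_-$. Write $j=k_+=k_-$. The image above has rank $j=\rk y$, so it has $\theta\leq-\theta(w)$. Applying the dual argument to its class, we find a subclass of rank $j$ with $\theta\geq\theta(w)$.

We may therefore take $w$ of rank $j$ with $\theta(w)>\delta/2$. Write $v=mw+y$ with $0<\rk y\leq j$. The same argument shows that $\rk y=j$ and produces a quotient class with $\theta\leq-m\theta(w)$. Hence $m\theta(w)\leq\delta$. So $m=1$ and $r=2j$, and in particular $j\geq2$.

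If $\alpha(\NS(X))$ is dense, then $Y$ is a sum of line bundles with $\theta<0$. Projecting to a summand gives $k_-=1$, a contradiction. Otherwise rescale $\alpha$ so that $\alpha(\NS(X))=\Z$. As $r=2j$, we have $\theta(w)\geq\frac12$. Choose a line bundle $L$ with $|\theta(L)|\leq\frac12$. After dualizing if necessary, we have $\theta(L)\leq0$. The class $v-w-[L]$ has rank $j-1$ and $\theta\leq0$. By Lemma \ref{lem:test}, it is the class of a bundle $Y'$ all of whose subobjects have $\theta\leq0$. By Lemma \ref{lem:hom}, some member has a nonzero map to $L$ or to $Y'$. This gives $k_-<j$, again a contradiction.

So $\delta\leq0$, and all members are semistable. For uniqueness, let $\alpha(x)<\mu(v)$. Applying \eqref{eq:lines} to $(x,\dots,x,c-(r-1)x)$ shows that $x\in S$. If all members are also $\mu_{\alpha'}$-semistable, then $\alpha'$ is bounded above on this half-space. Hence it is a nonnegative multiple of $\alpha$.
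\end{proof}

\section{Strictly semistable sheaves}\label{sec:ties}

In this section $X$ is not a curve of genus at most $1$, and $\alpha$ is a big class for which all members are semistable. The rank $r$ is arbitrary.

\subsection{Subclasses of equal slope}

\begin{lemma}\label{lem:stable}
Every class $y$ of positive rank is the class of a $\mu_\alpha$-stable bundle.
\end{lemma}

\begin{proof}
This is classical for curves, so let $\dim X\geq2$. We use induction on the rank. Choose a stable bundle $B$ and a line bundle $L$ with $[B]+[L]=y$ and $\mu(B)<\mu(y)$. Suppose that an extension $Y$ of $L$ by $B$ has a saturated subobject $F$ of smaller rank with $\mu(F)\geq\mu(y)$. Then $F$ has a nonzero image $L(-D)$ in $L$, and $F'=F\cap B$ is a proper saturated subobject of $B$. The extension $Y/F'$ has a rational splitting with poles bounded by $D$. Since $\alpha$ is big, only finitely many classes $[F']$ and $[D]$ can occur, independently of $Y$. By Grothendieck's lemma \cite[Lem.~1.7.9]{HL10}, the pairs $(F',D)$ lie in a bounded family.

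Choose a prime divisor $D_0$ contained in none of the $D$, with local equation $z$. Choose a function $h$ that is regular and nonconstant at the generic point of $D_0$, and a basis $(b_j)$ of $(L^{-1}\otimes B)_{D_0}$. Let $P_m$ be the space of principal parts along $D_0$ spanned by the $z^{-1}h^ib_j$ with $0\leq i\leq m$. Modulo $F'$, its image has dimension greater than $m$. The elements that are bad for $(F',D)$ map to polar parts of sections of $(L^{-1}\otimes B/F')^{\vee\vee}(D+D_0)$, and these sections form a space of bounded dimension. So the bad elements lie in a subspace whose codimension grows with $m$, uniformly in $(F',D)$. For large $m$ these subspaces do not cover $P_m$.
\end{proof}

Let $\Lambda_0=\ker\theta\subset\Lambda$ and $\Gamma=\Lambda_0/\Z v$. Elements of $\Gamma$ have a rank modulo $r$. We call them \emph{proper} if this rank is nonzero, and then identify them with classes of rank between $0$ and $r$. Let $P\subset\Gamma$ be the set of subclasses in $\Lambda_0$.

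\begin{lemma}\label{lem:signs}
\begin{enumerate}
\item Every proper element lies in $P\cup-P$.
\item If a sum of elements of $P$ is proper and has a term of rank different from $r/2$, then it lies in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be stable with $\theta(Y)=0$ and $\rk Y<r$. A nonzero map from a member to $Y$ has torsion cokernel, so $[Y]$ is a quotient class by (I). A nonzero map from $Y$ to a member is injective, so $[Y]$ is a subclass.

For (1), apply Lemma \ref{lem:hom} to a sum of two stable objects of classes $w$ and $v-w$.

For (2), first let $w_1,w_2\in P$ have a proper sum. If $\rk w_1+\rk w_2<r$, apply Lemma \ref{lem:hom} to $w_1,w_2$ and a stable object of class $v-w_1-w_2$. If $\rk w_1+\rk w_2>r$, apply it to the quotient classes $v-w_1,v-w_2$ and a stable object of class $w_1+w_2-v$. In both cases $w_1+w_2\in P$.

A sum of at least three terms can now be shortened without losing the hypotheses. If some term has rank $r/2$, merge it with a term of another rank. If not, then among any three terms there are two with a proper sum, and we merge these.
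\end{proof}

\subsection{The lexicographic slope}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\mathcal C\subset\Gamma_\R$ be the convex cone generated by $P$, and put $\mathcal L=\mathcal C\cap-\mathcal C$. A convex cone other than the whole space lies in a closed half-space. Restricting to its boundary and repeating, we obtain linear forms $\theta_1,\dots,\theta_s$ with common kernel $\mathcal L$ that are lexicographically negative on $\mathcal C\setminus\mathcal L$. Extend them to $\Lambda_\R$. Since they vanish on $v$, they have the form $\theta_i(w)=\rk w\cdot(\mu_{\alpha_i}(w)-\mu_{\alpha_i}(v))$.

By construction all members are $\mu_\bullet$-semistable. By Proposition \ref{prop:criterion}, all $\mu_\bullet$-stable objects of class $v$ are members. The same proposition gives alternative (1) if
\begin{equation}\label{eq:neutral}
\text{every proper element with image in $\mathcal L$ lies in $P$.}
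\end{equation}

Suppose that some proper element $\gamma_0$ with image in $\mathcal L$ has rank different from $r/2$. By Lemma \ref{lem:signs}(1) we may assume that $\gamma_0\in P$. Every $\gamma\in P$ with image in $\mathcal L$ occurs in a sum of elements of $P$ that vanishes in $\Gamma$: choose a rational relation in $\Gamma_\R$, then clear denominators and torsion. Adding such relations for $\gamma$ and $\gamma_0$, we write $-\gamma$ as a sum of elements of $P$ that includes $\gamma_0$. So $-\gamma\in P$ by Lemma \ref{lem:signs}(2). Together with Lemma \ref{lem:signs}(1), this proves \eqref{eq:neutral}.

If there is no such $\gamma_0$, then either \eqref{eq:neutral} is vacuous or alternative (2) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D} for Langton conditions]
All members are slope semistable. This is trivial for $r=1$, and it is Proposition \ref{prop:semistable} for $r\geq3$. For $r=2$, a destabilizing subclass $w$ would exceed the quotient class $v-w$ by an effective divisor, contradicting (I). Now $\Gamma_\R=0$, so $s=0$ in the proof above. The only possible element of rank $r/2$ is $v/2$, which lies in $P$ by Lemma \ref{lem:signs}(1). So \eqref{eq:neutral} always holds.
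\end{proof}

\section{Gieseker conditions on surfaces}\label{sec:surfaces}

Let $\U$ be a Gieseker condition on a surface $X$ with canonical bundle $\omega$. It is valuatively proper by \cite[Thm.~A]{AHLH23}. We now work with ordinary coherent sheaves, and a member is a sheaf in $\U$. Our task is to prove Proposition \ref{prop:three} in this setting, where deformations can be obstructed.

We equip each sheaf with an integer $N$, its \emph{level}, and put
\[
[F]=(\rk F,\ c_1(F),\ \chi(F)+N\rk F)\in\Lambda:=\Z\oplus\NS(X)\oplus\Z.
\]
A member is given the level for which its class is $v=(r,c,\chi_0)$. Subsheaves and quotients inherit the level. Subclasses and quotient classes are defined as before, and a subclass is \emph{saturated} if it is realized by a saturated subsheaf. We write $\pt=(0,0,1)$.

To \emph{raise the level} by one is to replace $F$ by $F\otimes\m_x$ for a generic point $x$. This preserves classes, exact sequences and membership. Membership is also preserved if $x$ is a generic point of a curve, because the finite exceptional set of a sheaf is invariant under automorphisms over its field of definition. In all statements we allow the level to be raised, just as we allow the field to be extended.

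\subsection{Generic modifications}

For torsion-free $F$, let $F_\ell$ be the kernel of a generic surjection $F\to\bigoplus_{i=1}^\ell K(x_i)$ at generic points $x_i$. In a local basis, $F\otimes\m_x=\bigoplus\m_xe_i$ is a flat limit of the sheaves $\bigoplus\m_{x_i}e_i$. So the sheaf obtained from $F$ by raising the level by $N$ generizes to $F_{N\rk F}$.

We use two known facts. The stack of sheaves is smooth at a torsion-free $F$ if $\Hom(F,F\otimes\omega)=H^0(\omega)$, see \cite{Art89} and \cite[\S4.5]{HL10}. The Quot scheme of quotients of given finite length of a vector bundle on $X$ is irreducible \cite[Thm.~6.A.1]{HL10}.

\begin{lemma}\label{lem:generic}
Let $F,G$ be torsion-free and $\ell\gg0$.
\begin{enumerate}
\item We have $\Hom(F_\ell,F_\ell\otimes\omega)=H^0(\omega)$. For every $m$ we have $\Hom(G_m,F_\ell)=\Hom(G_m,F_\ell\otimes\omega)=0$.
\item If $F$ and $G$ have the same rank, $c_1$ and $\chi$, then $F_\ell$ and $G_\ell$ are smooth points of the same irreducible component of the stack of sheaves.
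\end{enumerate}
\end{lemma}

\begin{proof}
(1) All maps extend to the reflexive hulls, so they lie in fixed finite-dimensional spaces. A modification of $F$ at $x$ by a functional $\lambda$ imposes a linear condition on a map $\phi$. In the first case $\lambda\phi(x)$ must be proportional to $\lambda$, and in the others it must vanish. For generic $(x,\lambda)$ this lowers the dimension, until only scalars, respectively only zero, remain.

(2) Connect the two hulls as in Lemma \ref{lem:deform}(1) and take the reflexive extension. This is a flat family with torsion-free fibers $B\subset F^{\vee\vee}$ and $B'\subset G^{\vee\vee}$. Choose $m$ with $\chi(B_m)=\chi(F_\ell)$. Any two consecutive terms of $F_\ell,B_m,B'_m,G_\ell$ lie in an irreducible family; for the outer pairs we use the Quot schemes of the hulls. All four are smooth points by (1).
\end{proof}

\begin{lemma}\label{lem:lift}
Let $F\subset E$ be a saturated subsheaf of rank $j$ of a member, with quotient $G$. For $N\gg0$, let $\tilde F$ and $\tilde G$ be generic points of the components through $F_{jN}$ and $G_{(r-j)N}$. After raising the level by $N$, the inclusion $F\subset E$ generizes to an extension of $\tilde G$ by $\tilde F$.
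\end{lemma}

\begin{proof}
Using local bases of $E$ adapted to $F$, we generize to an extension of $G_{(r-j)N}$ by $F_{jN}$. We have $\Ext^2(G_{(r-j)N},F_{jN})=0$ by Lemma \ref{lem:generic}(1) and Serre duality. So this extension lifts along every deformation of its two terms.
\end{proof}

\subsection{Opposite extensions}

\begin{lemma}\label{lem:opposite}
Let $F$ be a saturated subsheaf of a member $E$. If $v-[F]$ is a saturated subclass, then $F\oplus E/F$ is a member.
\end{lemma}

\begin{proof}
Take $\tilde F,\tilde G$ as in Lemma \ref{lem:lift}. By $\Theta$-reductivity, it suffices to show that $\tilde F\oplus\tilde G$ is a member. By Lemmas \ref{lem:generic}(2) and \ref{lem:lift}, general elements $e\in\Ext^1(\tilde G,\tilde F)$ and $e'\in\Ext^1(\tilde F,\tilde G)$ define members $E_e$ and $E_{e'}$. The equalities of Lemma \ref{lem:generic}(1) hold for $\tilde F,\tilde G$ in both orders, by semicontinuity. Put $p=h^0(\omega)$, and let $\beta(e,e')\in H^2(\cO_X)$ be the trace of the Yoneda product.

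We claim that for $N\gg0$ and every nonzero $\sigma\in H^0(\omega)$, the bilinear form $\langle\sigma,\beta\rangle$ has rank at least $2p$. The $\Ext^1$ groups have constant dimension near the pair $(A,B)=(F_{jN},G_{(r-j)N})$, so it is enough to check the claim there. By Serre duality, the rank in question is that of
\[
\sigma:\Ext^1(A,B)\to\Ext^1(A,B\otimes\omega).
\]
The cokernel of $\Ext^1(A,B)\to H^0(\mathcal Ext^1(A,B))$ embeds in $H^2(\mathcal Hom(A,B))$, whose dimension $b$ is independent of $N$. The sheaf $\mathcal Ext^1(A,B)$ is nonzero at the $jN$ generic points where $F$ was modified, and $\sigma$ vanishes at fewer than $p$ of them. So the rank is at least $jN-p-b$, which proves the claim.

It follows that the locus of $e$ for which $\beta(e,-)$ is not surjective has codimension greater than $p$. The same holds for $e'$. Every component of $\{\beta=0\}$ has codimension at most $p$, so none lies over these loci. Away from them, $\{\beta=0\}$ is a vector bundle over either factor. Hence it is irreducible and dominates both factors. Choose a general point $(e,e')$ of it.

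A map $E_e\to E_e\otimes\omega$ preserves $\tilde F$ and acts on $\tilde F$ and $\tilde G$ by forms $\sigma_1,\sigma_2$ with $(\sigma_1-\sigma_2)e=0$. Surjectivity of $\beta(e,-)$ gives $\sigma_1=\sigma_2$, so the map is a scalar. Thus $E_e$ is a smooth point.

Since $\beta(e,e')=0$ and the trace maps of $\tilde F$ and $\tilde G$ are injective, both Yoneda products of $e$ and $e'$ vanish. As $\Ext^2(\tilde G,\tilde F)=0$, the long exact sequences show that $e'$ lifts to $\Ext^1(E_e,E_e)$. Integrate the lift to a family $\cE$ over $R=K[[\pi]]$. The elementary modification $\cE'=\ker(\cE\to\tilde G)$ has special fiber $E_{e'}$. So $\pi\cE\subset\cE'\subset\cE$ defines a morphism $\ST_R\setminus0\to\U$. Its unique extension to the stack of sheaves has central fiber $\cE'/\pi\cE\oplus\cE/\cE'=\tilde F\oplus\tilde G$. By S-completeness this is a member.
\end{proof}

\subsection{Subtracting torsion classes}

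\begin{lemma}\label{lem:torsion}
Let $w$ be a saturated subclass.
\begin{enumerate}
\item The class $w-\pt$ is a saturated subclass, and $v-w+\pt$ is not.
\item For every prime divisor $D$ and every $m\in\Z$, the class $w-(0,D,m)$ is a saturated subclass.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F\subset E$ realize $w$, and put $j=\rk F$.

(1) Near a generic point $x$, choose a basis $e_1,\dots,e_r$ of $E$ such that $e_1,\dots,e_j$ span $F$. Let $y(s)$ be a nonconstant arc with $y(s)\equiv x\bmod s^2$. For $s\neq0$, let $E_s\subset E$ be the kernel of the functionals
\[
e_1^*(x),\ \dots,\ e_{r-1}^*(x),\ (e_1^*+se_r^*)(y(s)).
\]
The flat limit of $E_s$ is $E\otimes\m_x$, so the generic $E_s$ is a member. Its saturated subsheaf $F\cap E_s$ has colength $j+1$ in $F$, so it has class $w-\pt$. The flat limit of this subsheaf has colength one in $F\otimes\m_x$. If $v-w+\pt$ were a saturated subclass, then Lemma \ref{lem:opposite} and $\Theta$-reductivity would produce a member with torsion.

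(2) Let $T$ be a torsion-free quotient of $F|_D$ of rank one. Put $A=\ker(F\to T)$, and let $q:E\to G=E/A$ be the projection. The torsion subsheaf of $G$ is $T$. We will modify $A\subset E$ twice and then deform it to a saturated inclusion.

\emph{The modification.} Raise the level using a generic point $x_1$ of $D$. Choose a local basis of $E$ with $A=\langle ze_1,e_2,\dots,e_j\rangle$, where $z$ is an equation of $D$. Generize $E\otimes\m_{x_1}$ to $E'=\bigoplus\m_{x_i}e_i$. Here $x_2,\dots,x_r$ become generic points of $X$, with generic functionals subject to vanishing on $F$ for $i>j$. The functional at $x_1$ can be any functional on the fiber of $G$ that is nonzero on $T$. Put $A'=A\cap E'$ and $G'=E'/A'$. Then $E'$ is a member, $[A']=[A]+\pt$, and the torsion subsheaf of $G'$ is $T(-x_1)$.

Every map $E'\to G'\otimes\omega$ extends uniquely to a map $E\to G\otimes\omega$. Indeed, locally every map $\m_x\to\cO_X$ extends to $\cO_X$, and every map $\m_{x_1}\to\m_{x_1}\cO_D$ extends to a map $\cO_X\to\cO_D$.

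\emph{Removing the obstructions.} Apply the modification many times with generic functionals. As in Lemma \ref{lem:generic}(1), we obtain $\Hom(E',E'\otimes\omega)=H^0(\omega)$. By the same argument, the extension $\phi$ of any map $E'\to G'\otimes\omega$ is proportional to $q$ on the fibers at the generic points of $X$ and of $D$. The first condition shows that $\phi-\sigma q$ has values in $T\otimes\omega$ for some $\sigma\in H^0(\omega)$. The second then gives $\phi=\sigma q$. After renaming, we may assume that
\begin{equation}\label{eq:unobstructed}
\Hom(E,E\otimes\omega)=\Hom(E,G\otimes\omega)=H^0(\omega).
\end{equation}
This persists under further modifications, since maps extend. It implies that $E$ is a smooth point and that $\Ext^2(G,E)\to\Ext^2(E,E)$ is injective. So $\Ext^1(E,E)\to\Ext^1(A,E)$ is surjective. Hence the deformations of $A\to E$ with $A$ fixed are unobstructed. Every element of $\Ext^1(G,E)$ defines such a deformation to first order.

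\emph{A smoothing direction.} Choose a line bundle $L\subset E$ that is nonzero in the fiber of $G/T$ at the generic point of $D$. Apply the modification $N$ more times, now with functionals at the points of $D$ that vanish on $L$. Then $L'=L\cap E'$ agrees with $L$ near $D$. Let $T'$ be the torsion subsheaf of $G'$, and consider the exact sequence
\[
\Ext^1(G',L')\to\Ext^1(T',L')\to\Ext^2(G'/T',L').
\]
The last term has dimension at most $\dim\Hom(L,(G/T)^{\vee\vee}\otimes\omega)$. The middle term is $\Hom(T',L(D)|_D)$, whose dimension tends to infinity with $N$. Its nonzero elements are nonzero at the generic point of $D$. So for $N\gg0$ we obtain a class in $\Ext^1(G',E')$ whose image in $\mathcal Ext^1(T',G'/T')$ is nonzero at this point.

Integrate this class to a map $A'_R\to\cE$ over $R=K[[\pi]]$, with flat cokernel $\cG$. At the generic point of $D$ in the special fiber, $\cG$ has one relation $(z+\pi a,\pi u_{j+1},\dots,\pi u_r)$, in which some $u_i$ is a unit. So $\cG$ is locally free on the punctured spectrum of this local ring. As $G'$ is locally free along every other curve, the generic fiber of $\cG$ has no one-dimensional torsion. It has no zero-dimensional torsion either, because this is an open condition and holds for $G'$.

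We have shown that $w-(0,D,m)$ is a saturated subclass for arbitrarily negative $m$. Part (1) gives all other $m$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We check Proposition \ref{prop:three}. By Lemma \ref{lem:torsion}, saturated subclasses are stable under subtracting torsion classes. So every subclass is saturated. If $\tau$ is a nonzero torsion class, then $\tau-\pt$ is zero or a torsion class. Hence Lemma \ref{lem:torsion}(1) gives the rest of (I). By (I), a subsheaf of a member whose class is a quotient class is saturated. So (II) is Lemma \ref{lem:opposite}.

For (III), we use Lemma \ref{lem:lift} in place of Lemma \ref{lem:deform}. By Lemma \ref{lem:generic}(2), after raising the level, the generic quotient $\tilde G$ (resp.\ subsheaf $\tilde F$) specializes to $Y$ over a discrete valuation ring. The rest of the proof is unchanged.

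Lemma \ref{lem:hom} and Proposition \ref{prop:criterion} therefore hold for $\U$. At a high level, any bundle has a subsheaf of finite colength whose class has a prescribed last coordinate. Forgetting this coordinate, we see that the reflexive hulls of members satisfy (I) and Lemma \ref{lem:hom} in the sense of Section \ref{sec:numerical}. So Proposition \ref{prop:semistable} applies to them. With Proposition \ref{prop:criterion}, this gives Theorem \ref{thm:A} for $\U$.

By the same remark, Lemma \ref{lem:stable} holds for the present lattice $\Lambda$. The rest of Section \ref{sec:ties} then applies as written, except that the forms $\theta_i$ may now involve $\chi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D} for Gieseker conditions]
As before, all members are slope semistable. We may assume that $\Gamma$ has proper elements. The space $\Gamma_\R$ is a line with coordinate $\bar\chi(j,x,\chi)=\chi-j\chi_0/r$.

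We claim that $\mathcal L=0$. If all proper elements have rank $r/2$, then (I) gives $\bar\chi\leq0$ on $P$, and the claim follows. Otherwise $\mathcal L=\Gamma_\R$ would imply by \eqref{eq:neutral} that all proper elements are subclasses, contradicting (I).

Since $P$ is stable under subtracting $\pt$, we may take $\theta_1=\bar\chi$. The only possible element of rank $r/2$ with image in $\mathcal L$ is $v/2$, so \eqref{eq:neutral} holds. Thus $\U$ is the semistable locus for the lexicographic order on $(\mu,\chi/\rk)$, which is Gieseker semistability.
\end{proof}

\section{Exotic conditions}\label{sec:exotic}

We end by showing that two hypotheses of Theorem \ref{thm:A} are needed. Let $X=\mathbb P^1\times\mathbb P^1$ and $c=(1,0)$.

\begin{proposition}
There is a Langton condition $\U\subset\Coh_2^c$ that is not contained in the $\mu_\alpha$-semistable locus of any nonzero movable class $\alpha$.
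\end{proposition}

\begin{proof}
Let $S$ be obtained from $\{(x_1,x_2):x_1+x_2\leq0\}$ by removing $(-1,1)$ and adding $(2,-1)$. This set is stable under subtracting effective classes, and it contains exactly one of $x$ and $c-x$ for each $x$. Let $\U$ consist of the torsion-free sheaves all of whose rank one subsheaves have $c_1\in S$. This condition depends only on the reflexive hull. It is open by Grothendieck's lemma, since the excluded classes have $x_1+x_2\geq0$.

A map between two sheaves in $\U$ cannot have rank one, as the classes of its kernel and its image would both lie in $S$. So these sheaves are indecomposable, which gives $\Theta$-reductivity. For the same reason, two families in $\U$ over $R$ with the same generic fiber agree up to a power of $\pi$. This gives S-completeness.

Limits exist by Langton's algorithm. Suppose that a torsion-free special fiber $E$ has a saturated subsheaf $F$ of rank one with $c_1(F)\notin S$. The elementary modification along $E/F$ has as its special fiber an extension of $F$ by $E/F$. Since $c_1(E/F)\in S$, any offending subsheaf of it injects into $F$. If the process did not stop, the classes $c_1(F)$ would stabilize. The argument of \cite[Thm.~2.B.1]{HL10} would then give a subsheaf of the generic fiber with this class.

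Finally, the groups $H^1(\cO(3,-2))$ and $H^1(\cO(-5,4))$ are nonzero. So for $x=(2,-1)$ and $x=(-2,2)$ there are non-split extensions of $\cO(c-x)$ by $\cO(x)$. Their rank one subsheaves have class at most $x$ or strictly less than $c-x$, so both lie in $\U$. If both were semistable for $\alpha(x)=ax_1+bx_2$ with $a,b\geq0$, we would have $3a\leq2b$ and $4b\leq5a$. This forces $a=b=0$.
\end{proof}

\begin{example}
Let $r=3$, and consider the classes $x_1+x_2$ and $x_1+2x_2$. Neither admits strictly semistable sheaves, so their stable loci are Langton conditions. The union of the two loci consists of simple sheaves. For each $c_2$ it is a $\mathbb G_m$-gerbe over a universally closed algebraic space. By the uniqueness in Proposition \ref{prop:semistable}, it lies in no semistable locus. So, in contrast to the case of curves, universal closedness alone does not force semistability.
\end{example}

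\begin{thebibliography}{FHWZ25}

\bibitem[AHLH23]{AHLH23}
J.~Alper, D.~Halpern-Leistner, and J.~Heinloth.
Existence of moduli spaces for algebraic stacks.
{\em Invent. Math.}, 234(3):949--1038, 2023.

\bibitem[Art89]{Art89}
I.~V. Artamkin.
On deformation of sheaves.
{\em Math. USSR-Izv.}, 32(3):663--668, 1989.

\bibitem[AW45]{AW45}
E.~Artin and G.~Whaples.
Axiomatic characterization of fields by the product formula for valuations.
{\em Bull. Amer. Math. Soc.}, 51:469--492, 1945.

\bibitem[BDPP13]{BDPP13}
S.~Boucksom, J.-P. Demailly, M.~P\u{a}un, and T.~Peternell.
The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension.
{\em J. Algebraic Geom.}, 22(2):201--248, 2013.

\bibitem[Dr\'e99]{Dre99}
J.-M. Dr\'ezet.
Vari\'et\'es de modules alternatives.
{\em Ann. Inst. Fourier}, 49(1):57--139, 1999. arXiv:math/9802031.

\bibitem[FHWZ25]{FHWZ25}
A.~Fernandez Herrero, D.~Wei{\ss}mann, and X.~Zhang.
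There are no exotic compact moduli of sheaves on a curve.
arXiv preprint, 2025.

\bibitem[FPV24]{FPV24}
M.~Fava, N.~Pagani, and F.~Viviani.
A complete theory of smoothable compactified Jacobians of nodal curves.
arXiv:2412.03532, 2024.

\bibitem[GKP16]{GKP16}
D.~Greb, S.~Kebekus, and T.~Peternell.
Movable curves and semistable sheaves.
{\em Int. Math. Res. Not.}, (2):536--570, 2016.

\bibitem[Gle57]{Gle57}
A.~M. Gleason.
Measures on the closed subspaces of a Hilbert space.
{\em J. Math. Mech.}, 6:885--893, 1957.

\bibitem[HL10]{HL10}
D.~Huybrechts and M.~Lehn.
{\em The geometry of moduli spaces of sheaves}.
Cambridge University Press, second edition, 2010.

\bibitem[Hye41]{Hye41}
D.~H. Hyers.
On the stability of the linear functional equation.
{\em Proc. Nat. Acad. Sci. U.S.A.}, 27:222--224, 1941.

\bibitem[Lan75]{Lan75}
S.~G. Langton.
Valuative criteria for families of vector bundles on algebraic varieties.
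{\em Ann. of Math. (2)}, 101:88--110, 1975.

\bibitem[Viv23]{Viv23}
F.~Viviani.
On the classification of fine compactified Jacobians of nodal curves.
arXiv:2310.20317, 2023.

\bibitem[WZ25]{WZ25}
D.~Wei{\ss}mann and X.~Zhang.
A stacky approach to identifying the semistable locus of bundles.
{\em Algebr. Geom.}, 12(2):262--298, 2025.

\bibitem[Zha26]{Zha26}
X.~Zhang.
Finiteness of open substacks with proper moduli spaces.
arXiv:2610.16706, 2026.

\end{thebibliography}

\end{document}
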